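\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\ra}{\rightarrow}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cV}{\mathcal V}
\newcommand{\tB}{\widetilde B}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\fl}[1]{\left\lfloor #1\right\rfloor}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Brill-Noether loci of K3 sections]{Non-emptiness of higher rank Brill-Noether loci for curves on K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
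\keywords{Stable vector bundle, Brill-Noether locus, K3 surface, gonality sequence}
\subjclass[2020]{Primary: 14H60; Secondary: 14J28}

\begin{abstract}
Let $C$ be a smooth curve of genus $g\ge9$ which generates the Picard group of a K3 surface, and let $(d_r)$ be its gonality sequence. For $n,m\ge2$ with $nm\le g$, we show that $C$ carries a semistable bundle of rank $n$ and degree $d$ with $n+m$ independent sections if and only if $d\ge d_{n-1}+d_{m-1}$. With one possible exception, the bundle can be taken to be stable. This decides the existence of semistable bundles with $h^0\ge n+2$ in every rank $n$ for $d\le2g-2$, and in rank $2$ for all degrees. Two numerical lemmas are proved in an appendix.
\end{abstract}
\maketitle

\section{Introduction}

Let $C$ be a smooth complex projective curve of genus $g$. We write $B(n,d,k)$ for the locus of stable bundles on $C$ of rank $n$ and degree $d$ with $h^0\ge k$, and $\tB(n,d,k)$ for the corresponding locus of semistable bundles. The expected dimension of $B(n,d,k)$ is
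$$
\beta(n,d,k):=n^2(g-1)+1-k(k-d+n(g-1)).
$$
The first problem of Brill-Noether theory is to decide when these loci are non-empty. For $n=1$ the answer is recorded by the gonality sequence, $d_r$ being the least degree of a line bundle with $r+1$ sections. If $C$ is Brill-Noether general, then
\begin{equation}\label{gon}
d_r=g+r-\fl{\frac g{r+1}}\qquad(r\ge0).
\end{equation}

In higher rank the problem is well understood for $k\le n+1$ (see \cite{bgn,bbn,fno}). For $k\ge n+2$ the sign of $\beta(n,d,k)$ does not give the answer. There are sufficient conditions, obtained by degeneration in \cite{te} and from the virtual fundamental class in rank $2$ by Lange, Newstead and Strehl \cite{lns}. There are also necessary conditions, such as those of Paranjape and Ramanan \cite{pr}. For curves on K3 surfaces, Bakker and Farkas \cite{bf} computed the rank $2$ Clifford index. Feyzbakhsh and Li \cite{fl} extended this to rank $n$ for $g\ge n^2$ and bounded $h^0$ by a quadratic function of $d$. Stable bundles with many sections are obtained by restriction from the surface; for degree $2g-2$ see \cite{vo,fo,fl}. A wide gap remains between the necessary and the sufficient conditions, even in rank $2$.

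In this paper we close this gap for curves on K3 surfaces in a large range. Let $S$ be a K3 surface with $\operatorname{Pic}S=\ZZ H$ and let $C\in|H|$ be any smooth curve, of genus $g\ge9$. By Lazarsfeld's theorem \cite{la}, \eqref{gon} holds for $C$, and the general such $C$ is a Petri curve. We prove in Section \ref{main},\\

\noindent{\bf Theorem \ref{thmA}.}
{\it Let $n,m\ge2$ and $nm\le g$. Then $\tB(n,d,n+m)\ne\emptyset$ if and only if
$$d\ge d_{n-1}+d_{m-1}.$$
The same holds for $B(n,d,n+m)$, except possibly when $n=m=2$ and $d=2d_1$.}\\

\noindent{\bf Theorem \ref{thmB}.}
{\it Let $n,m\ge2$ and $nm>g$. Then $\tB(n,d,n+m)=\emptyset$ for all $d\le2g-2$.}\\

By Serre duality these statements cover all degrees in rank $2$ (Corollary \ref{rank2}). The answer is far from the expected one. The condition $\beta(n,d,n+m)\ge0$ asks for a degree of about $\frac{nm}{n+m}g$, whereas the true minimum in Theorem \ref{thmA} never exceeds $2g-2$.

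The emptiness statements carry over to a general curve of genus $g$. So do the existence statements for $g=9$ and $g=11$. We do not solve the problem for a general curve of arbitrary genus.

Section \ref{prelim} contains preliminaries on sheaves on $S$. In Section \ref{lower} we obtain the lower bound for $d$, using Lazarsfeld's kernel bundle as in \cite{la,bf}. The main work is the proof of existence. The bundles of least degree will be subsheaves of $F|_C$, where $F$ is a stable bundle on $S$, generated by $n+m$ sections which fail to generate $F$ at as many points as possible. In Section \ref{class} we find such sections by showing that a certain cohomology class is non-zero. In Section \ref{move} we show that all the points can be placed on $C$. Section \ref{further} contains examples, and the appendix contains the proofs of Lemmas \ref{num1} and \ref{num2}.

Throughout the paper $S$, $H$ and $C$ are as above and $g\ge9$.

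\section{Preliminaries}\label{prelim}

Stability on $S$ means slope stability. The Mukai vector of a sheaf is $v=(r,c_1,\ch_2+r)$, and $\langle(r,D,s),(r',D',s')\rangle=D\cdot D'-rs'-r's$. A stable sheaf has $v^2\ge-2$, so
\begin{equation}\label{muk}
v=(r,bH,s)\ \Longrightarrow\ rs\le b^2(g-1)+1 .
\end{equation}
We shall often use the fact that a saturated subsheaf of $V\otimes\cO_S$ either has $c_1\le-H$ or has the form $V_1\otimes\cO_S$.

\begin{lem}\label{sec}
Let $F$ be a stable bundle with $v(F)=(n,H,s)$ and let $V\subset H^0(F)$ have dimension $k$. Then $V\otimes\cO_S\ra F$ has generic rank $\min\{k,n\}$. Moreover:
\begin{enumerate}
\item[(i)] if $k<n$, it has rank $k$ outside a finite set;
\item[(ii)] if $k>n$, its cokernel has finite length $\ell$ and its kernel $N$ is a stable bundle with $v(N)=(k-n,-H,k-s+\ell)$.
\end{enumerate}
\end{lem}

\begin{proof}
The kernel has no sections. If it is non-zero, it therefore has $c_1\le-H$, and stability of $F$ forces the image to have rank $n$ and $c_1=H$. This gives the generic rank and the numerical part of (ii). The sheaf $N$ is reflexive and all its non-zero saturated subsheaves have $c_1\le-H$, so it is a stable bundle. In (i) the saturation of $V\otimes\cO_S$ in $F$ has $c_1\le0$, so the rank cannot drop along a curve.
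\end{proof}

For $2\le n\le g$ let $M_n$ be the moduli space of stable sheaves with Mukai vector $(n,H,\fl{g/n})$. It is non-empty, smooth and projective of dimension $2(g-n\fl{g/n})$ \cite{mu,yo}.

\begin{lem}\label{van}
Put $s=\fl{g/n}$, $t=\fl{g/m}$ and let $F\in M_n$, $F'\in M_m$. Then $F$ is locally free, has no higher cohomology, and $h^0(F)=n+s$. If $s+t>n+m$, then $F\otimes F'$ has no higher cohomology and
$$h^0(F\otimes F')=2g-2+nt+ms.$$
\end{lem}

\begin{proof}
Applying \eqref{muk} to $F^{**}$ shows that $F=F^{**}$. By stability $H^2(F)=H^2(F\otimes F')=0$. So $h^0(F)=n+s+j$ with $j=h^1(F)$. Lemma \ref{sec}(ii) and \eqref{muk} give $(s+j)(n+j)\le g$, whence $j=0$.

By Serre duality and Riemann-Roch it remains to show that every extension $0\ra F'^*\ra X\ra F\ra0$ splits. Now $v(X)=(n+m,0,s+t)$ violates Bogomolov's inequality. So $X$ has a locally free subsheaf $X_1$ with $c_1\ge H$. Non-zero subsheaves of $F'^*$ have $c_1\le-H$. Subsheaves of $F$ have $c_1\le H$, with equality only in rank $n$. Hence $X_1\ra F$ is an injection of bundles of the same rank and determinant, and so an isomorphism.
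\end{proof}

For $n,m\ge1$ we write
$$
D(n,m):=d_{n-1}+d_{m-1}=2g-2+n+m-\fl{\frac gn}-\fl{\frac gm}.
$$
This is increasing in both variables, and $D(n,m)\le2g-2$ if and only if $nm\le g$. Define also
$$
f(b,c):=\left\lceil b+c+\frac{bc(g-1)-1}{b+c}\right\rceil ,
$$
so that $f(1,c)=f(c,1)=d_c$. The next two lemmas are proved in the appendix.

\begin{lem}\label{num1}
Let $n,m\ge2$ and $(n,m)=\sum_i(b_i,c_i)$ with $b_i,c_i$ positive integers. Then $\sum_if(b_i,c_i)\ge\min\{D(n,m),2g-1\}$.
\end{lem}

\begin{lem}\label{num2}
Let $n,m\ge2$.
\begin{enumerate}
\item[(i)] If $nm\le g$, $(n,m)\ne(2,2)$ and $1\le i<n$, then
$$nD(i,m)-iD(n,m)>i(n-i).$$
For $n=m=2$, $i=1$, the left hand side is $0$.
\item[(ii)] If $nm>g$ and $1\le i\le n$, then $nD(i,m)>i(2g-2)$.
\end{enumerate}
\end{lem}

\section{The lower bound}\label{lower}

No stability is needed for the basic estimate.

\begin{prop}\label{gen}
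Let $n\ge1$, $m\ge2$ and let $E$ be a generated bundle of rank $n$ on $C$ with $H^0(E^*)=0$ and $h^0(E)\ge n+m$. Then
$$\deg E\ge\min\{D(n,m),2g-1\}.$$
\end{prop}

\begin{proof}
This is clear for $n=1$. Let $n\ge2$ and $V=H^0(E)$. We may assume that $\dim V=n+m$. The kernel $G$ of $V\otimes\cO_S\ra E$ is a bundle on $S$ with
$$v(G)=(n+m,\,-nH,\,n+m-\deg E+n(g-1)).$$
Since $H^0(G)=0$, all Harder-Narasimhan slopes of $G$ are negative. If $M_E$ is the kernel of $V\otimes\cO_C\ra E$, then $G/(V\otimes\cO_S(-H))=M_E$. Dualising, we get
$$0\ra G^*(-H)\ra V^*\otimes\cO_S\ra M_E^*\ra0 .$$
So $H^0(G^*(-H))=H^0(E^*)=0$, and the slopes of $G^*(-H)$ are negative too.

It follows that $G$ has a filtration with stable torsion-free factors of Mukai vectors $(b_i+c_i,-b_iH,s_i)$, where $b_i,c_i\ge1$ and $\sum(b_i,c_i)=(n,m)$. By \eqref{muk},
$$\deg E=\sum_i\big(b_i+c_i+b_i(g-1)-s_i\big)\ge\sum_if(b_i,c_i).$$
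Now apply Lemma \ref{num1}.
\end{proof}

\begin{cor}\label{nec}
Let $n,m\ge2$ and $d\le2g-2$. If $\tB(n,d,n+m)\ne\emptyset$, then $nm\le g$ and $d\ge D(n,m)$.
\end{cor}

\begin{proof}
Let $E$ be semistable with $h^0(E)\ge n+m$. The subsheaf generated by $H^0(E)$ is the direct sum of a trivial bundle and a generated bundle $E'$ with $H^0(E'^*)=0$. If $E'$ has rank $i$, then $h^0(E')\ge i+m$; in particular $i\ge1$. Semistability gives $\deg E'\le id/n\le 2g-2$. So $nD(i,m)\le id$ by Proposition \ref{gen}, and the result follows from Lemma \ref{num2}.
\end{proof}

\section{A non-zero class}\label{class}

In this section and the next we fix $n,m\ge2$ with $nm\le g$ and $(n,m)\ne(2,2)$. We put $M=M_n$, $M'=M_m$ and
$$
k=n+m,\quad s=\fl{\frac gn},\quad t=\fl{\frac gm},\quad\rho=g-ns,\quad\rho'=g-mt,
$$
$$\delta=s+t-k=2g-2-D(n,m).$$
Note that $s\ge m$ and $t\ge n$.

Let $F\in M$, let $V\subset H^0(F)$ have dimension $k$, and let $T$ be the cokernel of $V\otimes\cO_S\ra F$. By Lemma \ref{sec}(ii) and \eqref{muk}, the length of $T$ is at most $\delta$. It equals $\delta$ exactly when there is an exact sequence
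\begin{equation}\label{four}
0\ra F'^*\ra V\otimes\cO_S\ra F\ra T\ra0\qquad\mbox{with }F'\in M'.
\end{equation}
Let $Y$ be the set of pairs $(F,V)$ for which this happens. Our object in this section is to prove

\begin{prop}\label{nonempty}
$Y\ne\emptyset$.
\end{prop}

Let $v$ be the Mukai vector of $M$. We denote by $u\in H^*(M,\QQ)\otimes H^*(S,\QQ)$ the Mukai vector of a universal, possibly twisted, sheaf. It is well defined up to a factor $e^\eta$ with $\eta\in H^2(M,\QQ)$.

We need the following theorem of Markman \cite{ma}, in the form given in \cite[Section 2]{ob}. Consider two projective moduli spaces of stable sheaves on K3 surfaces $S_1,S_2$, with primitive Mukai vectors $v_1,v_2$ of positive square and universal classes $u_1,u_2$. Let $\lambda:H^*(S_1,\CC)\ra H^*(S_2,\CC)$ be an isometry with $\lambda(v_1)=v_2$. Then there is an isomorphism $\gamma$ between the graded complex cohomology rings of the two moduli spaces such that $(\gamma\otimes\lambda)(u_1)=e^\eta u_2$ for some $\eta$ of degree $2$.

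\begin{lem}\label{test}
Let $0\ne\alpha\in H^*(S,\CC)$ with $\langle\alpha,\alpha\rangle=\langle\alpha,v\rangle=0$. There exist a homomorphism $\psi$ from $H^*(M,\CC)$ to a graded commutative $\CC$-algebra $\Lambda$ and elements $h,\eta\in\Lambda$ of degree $2$ such that $h^\rho\ne0$ and
$$(\psi\otimes1)(u)=e^\eta(v+h\alpha).$$
\end{lem}

\begin{proof}
For $\rho=0$ take $\Lambda=\CC$ and $h=0$. For $\rho=1$ take $\Lambda=\CC[h]/(h^2)$ and use the fact that $u$ induces Mukai's isomorphism $H_2(M,\CC)\simeq v^\perp/\CC v$ (see \cite[Section 6.1]{hl}).

Let $\rho\ge2$. Take an elliptic K3 surface $S_0$ with fibre class $\varphi$ and distinct smooth fibres $\Gamma_1,\dots,\Gamma_\rho$. The Hilbert scheme $S_0^{[\rho]}$ is the moduli space with Mukai vector $v_0=(1,0,1-\rho)$, and it contains $\prod\Gamma_i$. On this subvariety the universal ideal sheaf has Mukai vector $v_0-h\varphi$, where $h$ is the sum of the point classes of the $\Gamma_i$. Clearly $h^\rho\ne0$. By Witt's theorem there is an isometry taking $(v,\alpha)$ to $(v_0,-\varphi)$. Let $\psi$ be Markman's isomorphism followed by restriction to $\prod\Gamma_i$.
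\end{proof}

\begin{proof}[Proof of Proposition \ref{nonempty}]
If $\delta=0$, then $s=m$ and we take $V=H^0(F)$. So suppose $\delta>0$.

It suffices to find $F\in M$, $F'\in M'$ and a non-zero tensor of rank $k'\le k$ in the kernel of
\begin{equation}\label{mult}
H^0(F)\otimes H^0(F')\ra H^0(F\otimes F').
\end{equation}
In fact, such a tensor defines a complex $F'^*\ra V\otimes\cO_S\ra F$ with $\dim V=k'$, $V\subset H^0(F)$ and $V^*\subset H^0(F')$. By Lemma \ref{sec},
$$\min\{k',m\}+\min\{k',n\}\le k',$$
which forces $k'=k$. Then $F'^*$ injects into the kernel of $V\otimes\cO_S\ra F$, which has the same rank and determinant. This gives \eqref{four}.

By Lemma \ref{van}, the spaces $H^0(F)$, $H^0(F')$ and $H^0(F\otimes F')$ are the fibres of possibly twisted bundles $A$, $A'$ and $W$ on $M\times M'$. Their ranks are $n+s$, $m+t$ and $w=2g-2+nt+ms$. Let $\pi:\PP(A\otimes A')\ra M\times M'$ be the bundle of lines and $R\subset\PP(A\otimes A')$ the locus of tensors of rank $\le k$. The fibres of $R$ have dimension $k(s+t)-1$, and
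$$e:=w-\big(k(s+t)-1\big)=\rho+\rho'-1 .$$
If $e\le0$, each fibre of $R$ meets the kernel of \eqref{mult}. If $e>0$, we regard \eqref{mult} as a section of the untwisted bundle $\pi^*W(1)$. It is then enough to show that
$$\Omega:=\pi_*\big([R]\cdot c_w(\pi^*W(1))\big)\in H^{2e}(M\times M',\QQ)$$
is non-zero.

By the Porteous formula, $\Omega$ is a universal polynomial in the Chern characters of $A,A',W$. This polynomial is unchanged when they are multiplied by $e^\eta,e^{\eta'},e^{\eta+\eta'}$ respectively. If $\ch A$ and $\ch A'$ are constants, it reduces to $\deg R\cdot c_e(W)$, where $\deg R>0$ is the degree of a fibre. In the twisted case these assertions are checked after pulling back to Severi-Brauer varieties over $M$ and $M'$ which carry universal bundles; this is injective on rational cohomology. By Grothendieck-Riemann-Roch,
$$
\ch A=\int_Su\,v(\cO_S),\qquad\ch A'=\int_Su'\,v(\cO_S),\qquad\ch W=\int_Su\,u' .
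$$

Choose $\xi,\xi'\in H^2(S,\CC)$ with
$$\xi^2=\xi'^2=-2,\qquad\xi\cdot\xi'=2,\qquad\xi\cdot H=s-n,\qquad\xi'\cdot H=t-m .$$
Then $\alpha=(1,\xi,-1)$ and $\alpha'=(1,\xi',-1)$ are isotropic. They are orthogonal to $v=(n,H,s)$ and $v'=(m,H,t)$ respectively. Moreover
$$
\int_S\alpha\,v(\cO_S)=\int_S\alpha'\,v(\cO_S)=\int_S\alpha\alpha'=0,\qquad\int_S\alpha v'=\int_Sv\alpha'=\delta .
$$
Apply the homomorphism $\psi\otimes\psi'$ given by Lemma \ref{test}. Up to the factors $e^\eta,e^{\eta'},e^{\eta+\eta'}$, the classes $\ch A$ and $\ch A'$ become constants and $\ch W$ becomes $w+\delta(h+h')$. The corresponding total Chern class is $\exp(\delta(h+h'))$. So $\Omega$ is mapped to
$$\deg R\cdot\frac{\delta^e}{e!}(h+h')^e,$$
which is non-zero since $e\le\rho+\rho'$.
\end{proof}

\section{Moving the points onto $C$}\label{move}

The sequence \eqref{four} is useful to us only if $T$ lives on $C$.

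\begin{prop}\label{onC}
For every $C\in|H|$ there is a point of $Y$ for which $T$ is an $\cO_C$-module.
\end{prop}

We may assume $\delta>0$. Consider the triples $(F,V,F\ra T)$ with $F\in M$, $V\subset H^0(F)$ of dimension $k$ and $T$ any quotient of length $\delta$. By \cite{el} they form a projective scheme of pure dimension $2\rho+k(s-m)+(n+1)\delta$. The set $Y$ is the zero locus of the map $V\ra H^0(T)$, and we give it the reduced structure. Fix an irreducible component $Y_0$. Then
\begin{equation}\label{dim}
\dim Y_0\ge2\rho+k(s-m)+(n+1)\delta-k\delta=\rho+\rho'+\delta .
\end{equation}
Let $\sigma$ be a symplectic form on $S$. The argument for the next lemma goes back to Mumford \cite{mum}.

\begin{lem}\label{lag}
At a general point of $Y_0$, the support $Z$ of $T$ consists of $\delta$ distinct points $z_i$. Near this point, $(F,F',z_1,\dots,z_\delta)$ embeds $Y_0$ as a Lagrangian submanifold of $M\times M'\times S^\delta$, for a symplectic form $\sigma_M+\sigma_{M'}-\sum z_i^*\sigma$.
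\end{lem}

\begin{proof}
We show first that $Y\ra M\times M'\times S^{(\delta)}$ is finite. Otherwise there is a non-constant family of sequences \eqref{four} over a smooth projective curve $\Sigma$, with $F$, $F'$ and the support of $T$ fixed. The spaces $V$ form a subbundle $\cV\subset H^0(F)\otimes\cO_\Sigma$ of negative degree. Let $\Gamma\in|H|$ be a smooth curve missing the support of $T$. Since $F'$ is simple, there is a line bundle $L$ on $\Sigma$ and an exact sequence
$$0\ra F'^*|_\Gamma\boxtimes L\ra\cO_\Gamma\boxtimes\cV\ra F|_\Gamma\boxtimes\cO_\Sigma\ra0 .$$
Comparing $c_1$ gives $m\deg L=\deg\cV<0$, while comparing $\ch_2$ gives $\deg L=0$. This is a contradiction.

A flat family $\cF$ of sheaves on $S$ over a smooth affine base defines a $2$-form $\tau(\cF)$ on the base, by pairing the trace of the square of its Atiyah class with $\sigma$. This form is additive in exact sequences and is unchanged on dualising a family of bundles. It gives Mukai's symplectic forms $\sigma_M$, $\sigma_{M'}$ on $M$, $M'$. After normalisation it gives $\sigma$ for the family of points of $S$ (see \cite[Chapter 10]{hl}).

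Suppose that the general $T$ is supported at $j$ points $z_i$ with multiplicities $m_i$. On a suitable \'etale open set of $Y_0$, the sequences \eqref{four} form a family and $T$ is filtered by the sheaves $\cO_{z_i}$. Hence $\sigma_M+\sigma_{M'}-\sum m_iz_i^*\sigma$ vanishes there. This form is symplectic on $M\times M'\times S^j$, so finiteness gives $\dim Y_0\le\rho+\rho'+j$. The lemma now follows from \eqref{dim}.
\end{proof}

For $Z$ as in Lemma \ref{lag}, let $P_Z\subset|H|$ be the linear system of curves through $Z$. The determinants of $n$-tuples of sections in $V$ generate the Fitting ideal of $T$, which is the ideal of $Z$. So $P_Z$ has base scheme $Z$, and its general member is smooth.

\begin{lem}\label{bir}
The map $\phi:S\dashrightarrow\PP^r$ defined by $P_Z$ is birational onto its image.
\end{lem}

\begin{proof}
Put $d=2g-2-\delta=D(n,m)$ and $x=r-2$. We have $r\ge g-\delta$ and $d\ge d_1+d_2\ge\frac{7g}6+3$. Hence
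$$x\ge d-g\ge\frac g6+3\qquad\mbox{and}\qquad d\le g+x<7x .$$
All members of $|H|$ are integral, so $\phi$ is generically finite, of degree $a$ say. Since $\operatorname{Aut}S$ is trivial \cite[Corollary 15.2.12]{hu}, we have $a\ne2$.

Suppose $a\ge3$. A general $C\in P_Z$ is then an $a$-sheeted cover of a non-degenerate curve in $\PP^{x+1}$ of degree $d'=d/a<3x$. By Castelnuovo's bound, this curve has geometric genus
$$g'\le\max\{d'-x-1,\ 2d'-3x-2\}.$$
Its gonality is at most $(g'+3)/2$. Therefore
$$2d_1\le a(g'+3)\le\max\{d-3(x-2),\ 2d-3(3x-1)\}.$$
The right hand side is at most $\max\{g-2x+6,\,2g-7x+3\}\le g$, contradicting \eqref{gon}.
\end{proof}

The following is a form of a classical result of Severi and Lefschetz (compare \cite{cv}).

\begin{lem}\label{mono}
The local system $H^1(C,\QQ)$ on the set of smooth members of $P_Z$ is irreducible.
\end{lem}

\begin{proof}
Let $\widetilde S$ be the blow-up of $S$ in $Z$. By Lemma \ref{bir} and the decomposition theorem, $R\phi_*\QQ_{\widetilde S}[2]$ is the sum of a simple perverse sheaf and sheaves supported at points. By Brylinski's theorem \cite[Section 5]{br}, the Radon transform is an equivalence between the categories of perverse sheaves on $\PP^r$ and on $P_Z$, both taken modulo constant sheaves. So our local system has at most one non-constant irreducible constituent. By Deligne's theorems it is semisimple, and it has no invariants because $H^1(\widetilde S,\QQ)=0$.
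\end{proof}

\begin{proof}[Proof of Proposition \ref{onC}]
The curves $C$ with the required property form a closed subset of $|H|$, because $Y$ is projective. Let $U\subset Y_0$ be a smooth dense open set on which the conclusions of Lemma \ref{lag} hold and $\dim P_Z$ is constant. Then
$$I:=\{(y,C)\;|\;y\in U,\ C\in P_Z\mbox{ smooth}\}$$
is smooth and irreducible. Let $\Xi$ be the closure of its image in $|H|$. We must show that $\Xi=|H|$.

Suppose not. Shrink $I$ so that it maps submersively to the smooth locus of $\Xi$, and so that $q:I\ra M\times M'\times|H|$ has constant rank. The form $\sigma$ identifies the normal bundle of $C$ with $K_C$. Thus the conormal space of $\Xi$ at $C$ is a subspace
$$\mathfrak a_C\subset H^0(K_C)^*=H^1(\cO_C).$$
It is non-zero and proper, since $0<\dim\Xi<g$. We claim that it is the Lie algebra of an abelian subvariety of the Jacobian of $C$.

Let $(y,C)\in I$. Let $\nu:T_yU\ra K_C|_Z$ assign to a tangent vector the components normal to $C$ of the velocities of the $z_i$. Let $\epsilon:H^0(K_C)\ra K_C|_Z$ be evaluation. Then
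$$T_{(y,C)}I=\{(\theta,\omega)\;|\;\nu(\theta)=\epsilon(\omega)\}.$$
So $T_C\Xi=\epsilon^{-1}(\operatorname{Im}\nu)$ and $\mathfrak a_C=\epsilon^*\big((\operatorname{Im}\nu)^\perp\big)$.

Now $(K_C|_Z)^*=\bigoplus T_{z_i}C$. A vector $\zeta$ in this space annihilates $\operatorname{Im}\nu$ if and only if $(0,0,\zeta)$ is orthogonal to $T_yU$ for the symplectic form of Lemma \ref{lag}. As $T_yU$ is Lagrangian, this means that $(0,0,\zeta)\in T_yU$. So $(\operatorname{Im}\nu)^\perp$ is precisely the tangent space to the fibre of $q$.

On the other hand, $\epsilon^*$ is the differential at $Z$ of the Abel-Jacobi map. Hence the map $y\mapsto\cO_C(Z)$, from a fibre of $q$ to $\operatorname{Pic}^\delta(C)$, has differential with the same image $\mathfrak a_C$ at every point. An irreducible subvariety of an abelian variety with constant tangent space is a translate of an abelian subvariety. This proves the claim.

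Under the isomorphism $H^1(\cO_C)\simeq H^1(C,\mathbb R)$, the subspace $\mathfrak a_C$ is therefore defined over $\QQ$. It varies continuously with $C$, so it is locally constant. Fix a general $y\in U$ and let $C$ vary. We obtain a non-zero proper local subsystem of $H^1(C,\QQ)$ over a Zariski open subset of $P_Z$, contradicting Lemma \ref{mono}.
\end{proof}

\section{Main Theorem}\label{main}

\begin{prop}\label{stable}
Let $n,m\ge2$, $nm\le g$ and $(n,m)\ne(2,2)$. There is a generated bundle $E$ on $C$ of rank $n$ and degree $D(n,m)$, with $h^0(E)\ge n+m$, such that for any $p\in C$ every bundle $E'$ with $E\subset E'\subset E(p)$ is stable.
\end{prop}

\begin{proof}
Take $(F,V)$ as in Proposition \ref{onC} and let $E$ be the image of $V\otimes\cO_C\ra F|_C$. The cokernel of this map is $T$, so $\deg E=2g-2-\delta=D(n,m)$. Since $H^0(F(-H))=0$, the space $V$ injects into $H^0(E)$. A non-zero map $E\ra\cO_C$ would give a non-zero element of $V^*\subset H^0(F')$ vanishing on $C$. As $H^0(F'(-H))=0$, we get $H^0(E^*)=0$.

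Let $E_1\subset E$ be a subbundle of rank $j$ with $0<j<n$. Put $i=n-j$ and $V_1=V\cap H^0(E_1)$. We claim that
\begin{equation}\label{quot}
\deg(E/E_1)\ge D(i,m).
\end{equation}
By Lemma \ref{sec}, a subspace of $V$ of dimension $l\ne n$ generates a subsheaf of rank $\min\{l,n\}$ of $F|_C$. So either $\dim V_1\le j$, or $i=1$ and $\dim V_1=n$. If $i=1$, then $h^0(E/E_1)\ge m$ and $\deg(E/E_1)\ge d_{m-1}=D(1,m)$. If $i\ge2$, then $h^0(E/E_1)\ge i+m$ and \eqref{quot} follows from Proposition \ref{gen}.

Now let $E'/E$ have length $l$. Let $E_1'\subset E'$ be a subbundle of rank $j$ and put $E_1=E_1'\cap E$. Since $E_1'\subset E_1(p)$, the length of $E_1'/E_1$ is at most $\min\{l,j\}$. By \eqref{quot} and Lemma \ref{num2}(i),
$$
n\deg(E'/E_1')-i\deg E'>ij+n\max\{0,l-j\}-il .
$$
The right hand side equals $i(j-l)$ if $l\le j$ and $j(l-j)$ if $l\ge j$. It is therefore non-negative, and $E'$ is stable.
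\end{proof}

\begin{theorem}\label{thmA}
Let $n,m\ge2$ and $nm\le g$. Then $\tB(n,d,n+m)\ne\emptyset$ if and only if
$$d\ge d_{n-1}+d_{m-1}.$$
The same holds for $B(n,d,n+m)$, except possibly when $n=m=2$ and $d=2d_1$.
\end{theorem}

\begin{proof}
Since $D(n,m)\le2g-2$, the condition is necessary by Corollary \ref{nec}. For $(n,m)\ne(2,2)$, Proposition \ref{stable} gives stable bundles with $n+m$ sections in $n$ consecutive degrees starting from $D(n,m)$. Tensoring by effective line bundles gives all larger degrees.

Let $n=m=2$. If $A$ is a pencil of degree $d_1$, then $A\oplus A\in\tB(2,2d_1,4)$. A general curve has two non-isomorphic such pencils, and a general positive elementary transformation of their direct sum is stable. By specialisation, $C$ carries a semistable, hence stable, bundle $E$ of degree $2d_1+1$ with $h^0(E)\ge4$.

This bundle has only finitely many line subbundles of degree $d_1$. Indeed, any two of them, say $A_1$ and $A_2$, have the same fibre at exactly one point. They are not isomorphic, since otherwise a combination of the two inclusions would vanish at that point, contradicting stability. A third one satisfies
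$$\det E\simeq A_1\otimes A_3(x_1)\simeq A_2\otimes A_3(x_2)$$
for some points $x_1,x_2$. As $C$ is not hyperelliptic, this determines $x_1$ and hence $A_3$.

A general positive elementary transformation of $E$ is therefore stable of degree $2d_1+2$. We conclude by tensoring as before.
\end{proof}

\begin{theorem}\label{thmB}
Let $n,m\ge2$ and $nm>g$. Then $\tB(n,d,n+m)=\emptyset$ for all $d\le2g-2$.
\end{theorem}

\begin{proof}
This is contained in Corollary \ref{nec}.
\end{proof}

\begin{rem}
By semicontinuity, every locus $\tB(n,d,k)$ shown here to be empty is also empty on a general curve of genus $g$. A very general curve of genus $9$ or $11$ generates the Picard group of a K3 surface \cite{mm,mu2}. In these two genera both theorems therefore hold in full for a general curve.
\end{rem}

\section{Further results in rank 2}\label{further}

In rank $2$, Serre duality reduces the Brill-Noether problem to the range $d\le2g-2$.

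\begin{cor}\label{rank2}
Let $k\ge4$ and $d\le2g-2$. Then $\tB(2,d,k)\ne\emptyset$ if and only if $d\ge d_1+d_{k-3}$, that is,
$$k-d+2g-2\le\fl{\frac g2}+\fl{\frac g{k-2}} .$$
The same holds for $B(2,d,k)$ when $(d,k)\ne(2d_1,4)$.
\end{cor}

\begin{proof}
Combine Theorems \ref{thmA} and \ref{thmB}, noting that $D(2,k-2)>2g-2$ when $2(k-2)>g$.
\end{proof}

For comparison, the value of the rank $2$ Clifford index \cite{bf} gives $d\ge2d_1+2(k-4)$. This agrees with Corollary \ref{rank2} for $k=4$. For fixed $k\ge5$ the true bound is larger by about $\left(\frac12-\frac1{k-2}\right)g$.

\begin{ex}
Let $g=6j\ge12$. The least degree of a stable bundle of rank $2$ with $5$ sections is $7j+3$, and $\beta(2,7j+3,5)=-j-3$. More generally, for fixed $n,m\ge2$,
$$\beta(n,D(n,m),n+m)=-\frac{(nm-n-m)^2}{nm}\,g+O(1).$$
So for every $(n,m)\ne(2,2)$ and all large $g$ there are Petri curves on which some $B(n,d,n+m)$ is non-empty, although its expected dimension is negative of order $g$.
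\end{ex}

\begin{ex}
On a general curve of genus $11$, a stable bundle of rank $2$ with $5$, $6$ or $7$ sections exists exactly for $d\ge17$, $d\ge19$ or $d\ge20$ respectively. There is none with $8$ sections and $d\le20$.
\end{ex}

\section*{Appendix. Proofs of Lemmas \ref{num1} and \ref{num2}}

\begin{proof}[Proof of Lemma \ref{num1}]
Suppose first that $b,c\ge2$ and put $y=bc/(b+c)$. Since $\fl{g/b}\ge(g+1)/b-1$, we have $D(b,c)\le2g+b+c-(g+1)/y$. Hence
$$
f(b,c)-D(b,c)\ge(g-1)y+\frac{g+1}y-2g-\frac14\ge2\sqrt{g^2-1}-2g-\frac14>-1 .
$$
So $f(b,c)\ge D(b,c)=f(b-1,1)+f(1,c-1)$.

We may therefore assume that each pair $(b_i,c_i)$ has an entry equal to $1$, so that $f(b_i,c_i)=d_{b_i+c_i-1}$. There are then at least two pairs. Since $4d_1>2g$, we may assume that there are at most three.

{\it Two pairs.} If they are $(n-1,1)$ and $(1,m-1)$, the sum is $D(n,m)$. Otherwise, up to symmetry, they are $(p-1,1)$ and $(q-1,1)$ with $3\le p\le q$. The inequality $d_{p-1}+d_{q-1}\ge D(p+q-2,2)$ reads
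$$\fl{\frac gp}+\fl{\frac gq}\le\fl{\frac g2}+\fl{\frac g{p+q-2}} .$$
It suffices to show that $\frac gp+\frac gq-\frac g2\le\fl{\frac g{p+q-2}}$. The left hand side is positive only for $p=3$ and $q=3,4,5$. In these cases we need $\frac g6\le\fl{\frac g4}$, $\frac g{12}\le\fl{\frac g5}$ and $\frac g{30}\le\fl{\frac g6}$, all of which hold for $g\ge9$.

{\it Three pairs.} Here $n,m\ge3$. Since $3d_2>2g$, we may assume that one pair is $(1,1)$. By the previous case the sum is at least $d_1+D(n-1,m-1)$. For $r\ge2$ we have $d_r-d_{r-1}\le1+\lceil g/6\rceil$. So, for $g\ge9$,
$$D(n,m)-D(n-1,m-1)\le2+2\lceil g/6\rceil\le\lceil g/2\rceil+1=d_1 .\qedhere$$
\end{proof}

\begin{proof}[Proof of Lemma \ref{num2}]
(i) For $i=1$ the assertion is
$$(n-1)(d_{m-1}-2)>g-\fl{g/n}.$$
For $n=2$ and $m\ge3$ it follows from $\fl{g/2}>\fl{g/3}$. For $n\ge3$ the left hand side is at least $(n-1)(g/2-1)$, which suffices since $g\ge9$.

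For $i\ge2$ we use $d_{m-1}\ge g/2+1$ to get
\begin{align*}
nD(i,m)-iD(n,m)-i(n-i)&=(n-i)(g-1-i+d_{m-1})-n\fl{\frac gi}+i\fl{\frac gn}\\
&>(n-i)\left(g\Big(\frac32-\frac1i-\frac1n\Big)-i\right)-i .
\end{align*}
So it is enough that $g(\frac32-\frac1i-\frac1n)\ge2i$. For $i\ge4$ this follows from $g\ge2n$. For $i=2,3$ the left hand side is at least $2g/3\ge6$.

(ii) Put $t=\fl{g/m}<n$. If $i>t$, then $D(i,m)>2g-2$ and we are done. If $i\le t$, then $D(i,m)/i\ge D(t,m)/t$ by (i). Since $m>g/(t+1)$,
$$D(t,m)=2g-2+m-\fl{\frac gt}>2g-2-\frac g{t(t+1)} .$$
Hence
$$\frac niD(i,m)\ge\frac{t+1}tD(t,m)>2g-2+\frac{2g-2}t-\frac g{t^2}>2g-2 .\qedhere$$
\end{proof}

\end{document}
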